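# Characterizations of Uniform Rectifiability and Lipschitz Differentiability via Hajłasz–Sobolev Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an Ahlfors regular subset of $\mathbb R^n$ is uniformly rectifiable if its Lipschitz functions can be approximated, off a Carleson family of cubes, from spaces of bounded dimension. This answers a question of David and Semmes, and we find the optimal rate at which the dimension may be allowed to grow. The same construction shows that the Hajłasz–Sobolev space $\dot M^{1,2}$ of a regular set is isomorphic to a Hilbert space exactly when the set is uniformly rectifiable. On a complete doubling metric measure space, we show that $M^{1,p}$, $1<p<\infty$, is reflexive exactly when the space is a Lipschitz differentiability space.

## 1 Introduction

Let $d\in(0,n]$, let $E\subset\mathbb R^n$ be a closed set with more than one point, and let $\mu=\mathcal H^d|_E$. We assume that $E$ is *$d$-regular*, that is,
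$$C^{-1}r^d\le\mu(B(x,r))\le Cr^d\qquad(x\in E,\ 0<r\le\operatorname{diam}E).$$
The set $E$ is *uniformly rectifiable* if $d$ is an integer and each such $E\cap B(x,r)$ contains a compact set of measure at least $cr^d$ that is $C$-bi-Lipschitz equivalent to a subset of $\mathbb R^d$, with $c>0$ and $C$ independent of the ball. See [DS] for equivalent definitions.

We fix finitely many adjacent systems of dyadic cubes on $E$, as provided by [HK], and call one of them $\mathcal D$. Each system is a sequence of successively finer Borel partitions of $E$. There are $\varrho,c_0\in(0,1)$ such that a cube $Q$ of generation $k$ has a side $\ell(Q)=8\varrho^k$ and a centre $x_Q\in Q$ with
$$E\cap B(x_Q,c_0\ell(Q))\subset Q,\qquad\operatorname{diam}Q\le\ell(Q).$$
Adjacency means that each $E\cap B(x,r)$ as above lies in a cube of side comparable to $r$ from one of the systems. If $E$ is bounded, the systems start from the cube $E$, with side comparable to $\operatorname{diam}E$. Cubes are labelled by their generations, and a subcube means a descendant. A family $\mathcal F$ of cubes from one system is *Carleson* with constant $C$ if
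$$\sum_{Q\in\mathcal F,\,Q\subset P}\mu(Q)\le C\mu(P)$$
for every cube $P$ of that system.

For a linear space $V$ of functions on a cube $R$, put $\operatorname{dist}_R(u,V)=\inf_{v\in V}\sup_R|u-v|$.

**Definition 1.1.** A collection $\{V_R\}_{R\in\mathcal D}$ of such spaces is *$\epsilon$-approximating* if, for every 1-Lipschitz $u:E\to\mathbb R$, the family
$$\{R\in\mathcal D:\ \operatorname{dist}_R(u,V_R)>\epsilon\ell(R)\}$$
is Carleson, with a constant independent of $u$. Let $m_E(\epsilon)$ be the least value of $\sup_R\dim V_R$ over all $\epsilon$-approximating collections.

The set $E$ satisfies the *WALA* (weak approximation of Lipschitz functions by affine functions) if the affine functions are $\epsilon$-approximating for every $\epsilon>0$. It satisfies the *generalized WALA* if some collection of spaces of bounded dimension has this property.

David and Semmes [DS] proved that uniformly rectifiable sets satisfy the WALA, and they raised the converse problem for both conditions. Our first result solves it in a sharp form.

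**Theorem 1.1.** *Let $E\subset\mathbb R^n$ be $d$-regular and let $\alpha=d+1-\lceil d\rceil\in(0,1]$.*

*(i) If $E$ is not uniformly rectifiable, then there is $c>0$ such that $m_E(\epsilon)\ge c\epsilon^{-\alpha}$ for all small $\epsilon$.*

*(ii) Uniform rectifiability, the WALA, the generalized WALA and the condition $\liminf_{\epsilon\to0}\epsilon^\alpha m_E(\epsilon)=0$ are equivalent.*

*The exponent $\alpha$ cannot be improved:*

*(iii) For each $d>0$, some Euclidean space contains a $d$-regular set $E$ that is not uniformly rectifiable and satisfies $m_E(\epsilon)\le C\epsilon^{-\alpha}$ for $\epsilon\in(0,1)$.*

The same obstruction can be seen in the Sobolev spaces of Hajłasz [H]. From now on, $X$ is a complete metric space, with distance written $|x-y|$, carrying a doubling Borel measure $\mu$ that is finite and positive on balls.

**Definition 1.2.** Let $p\in(1,\infty)$. A measurable $g\ge0$ is a *gradient* of a measurable function $u$ if
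$$|u(x)-u(y)|\le|x-y|\,[g(x)+g(y)]\tag{1.1}$$
for all $x,y$ outside a null set. The space $\dot M^{1,p}(X)$, taken modulo constants, is normed by $\inf_g\|g\|_p$. The Banach space $M^{1,p}(X)$ is normed by $\|u\|_p+\inf_g\|g\|_p$.

**Theorem 1.2.** *Let $E\subset\mathbb R^n$ be $d$-regular and let $p\in(1,\infty)$. The following are equivalent.*

*(i) $E$ is uniformly rectifiable.*

*(ii) $\dot M^{1,p}(E)$ is isomorphic to a subspace of an $L^p$ space.*

*(iii) $\dot M^{1,p}(E)$ has an equivalent uniformly convex norm.*

*(iv) The spaces $\ell^\infty_N$, $N\in\mathbb N$, do not embed linearly in $\dot M^{1,p}(E)$ with bounded distortion.*

*In particular, $\dot M^{1,2}(E)$ is isomorphic to a Hilbert space if and only if $E$ is uniformly rectifiable.*

The qualitative counterpart of Theorem 1.2 holds on every $X$. For a Lipschitz function $u$, let $\operatorname{Lip}u(x)$ and $\operatorname{lip}u(x)$ be the upper and lower limits of $r^{-1}\sup_{B(x,r)}|u-u(x)|$ as $r\to0$.

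**Definition 1.3.** $X$ is a *Lipschitz differentiability space* if it is covered, up to a null set, by countably many Borel sets $U_i$ that admit Lipschitz maps $\varphi_i:X\to\mathbb R^{n_i}$, $n_i\ge0$, with the following property. For every Lipschitz $u$ and almost every $x\in U_i$, there is a unique $Du(x)\in\mathbb R^{n_i}$ with $\operatorname{Lip}(u-Du(x)\cdot\varphi_i)(x)=0$.

**Theorem 1.3.** *Let $p\in(1,\infty)$. If $X$ is a Lipschitz differentiability space, then $M^{1,p}(X)$ is reflexive and separable. Otherwise $M^{1,p}(X)$ contains an isomorphic copy of $\ell^\infty$, and so is neither reflexive nor separable.*

Our constructions have a parallel in the scale-by-scale view of (1.1), introduced in [KYZ] and developed by Gogatishvili, Koskela and Zhou [GKZ]. There a function has one gradient for each dyadic scale, and its $\dot M^{1,p}$ norm is the $L^p(\ell^\infty)$ norm of this sequence. By [GKZ, Section 4], a function whose gradients die out at fine scales is constant under a suitable Poincaré inequality, while without one it may be a Cantor staircase. We show that a failure of rectifiability or of differentiability always produces such staircases. Staircases living on disjoint ranges of scales add up as in $\ell^\infty$, and this gives all three obstructions.

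Section 2 contains the main construction and the proof of Theorem 1.1. Theorems 1.2 and 1.3 are proved in Sections 3 and 4. Earlier work is discussed in the remarks that close these sections.

We write $A\lesssim B$ if $A\le CB$, with $C$ independent of the functions, cubes and scales involved, and $A\sim B$ for a two-sided bound. The average of $v$ on a set $A$ is $v_A$, and $\mathcal M$ is the Hardy–Littlewood maximal operator. Matrices carry the Hilbert–Schmidt norm.

## 2 Proof of Theorem 1.1

We use the criterion of bilateral approximation by unions of planes [DS, Part II, Proposition 3.18].

**Lemma 2.1.** *Let $d<n$ be an integer. Call $Q\in\mathcal D$ $\epsilon$-good if there is a union $\Pi$ of affine $d$-planes such that, within $B(x_Q,2\ell(Q))$, each point of $E$ is at distance at most $\epsilon\ell(Q)$ from $\Pi$ and each point of $\Pi$ is at distance at most $\epsilon\ell(Q)$ from $E$. If, for every $\epsilon>0$, the cubes that are not $\epsilon$-good form a Carleson family, then $E$ is uniformly rectifiable.*

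From this we obtain many localized maps whose derivatives have almost the same nonzero mean.

**Lemma 2.2.** *Suppose that $E$ is not uniformly rectifiable. There are an orthogonal projection $\pi$ of $\mathbb R^n$ with $\dim\ker\pi<d$ and a constant $L\ge1$ with the following property. For each $\eta>0$, one of the dyadic systems contains a non-Carleson family $\mathcal G$ such that every $Q\in\mathcal G$ admits a smooth map $\Phi_Q:\mathbb R^n\to\mathbb R^n$, vanishing on $E\setminus Q$, with*
$$|\Phi_Q|\le L\ell(Q),\qquad|D\Phi_Q|\le L,\qquad|D\Phi_Q(x)-D\Phi_Q(y)|\le\frac{L|x-y|}{\ell(Q)},\tag{2.1}$$
$$|(D\Phi_Q)_Q-\pi|\le\eta.\tag{2.2}$$

*Proof.* An $n$-regular set is uniformly rectifiable, so $d<n$. If $d$ is an integer, choose $\epsilon_0$ such that the family $\mathcal F$ of cubes that are not $\epsilon_0$-good is non-Carleson. Otherwise let $\mathcal F=\mathcal D$, which is also non-Carleson.

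Let $\mu_R$ be the image of $\ell(R)^{-d}\mu$ under $x\mapsto(x-x_R)/\ell(R)$. These measures have compact metrizable closure in the vague topology, and a finite union of Carleson families is Carleson. Hence there is a measure $\nu$ such that
$$\{R\in\mathcal F:\mu_R\in\mathcal U\}\ \text{ is non-Carleson for every neighbourhood }\mathcal U\text{ of }\nu.\tag{2.3}$$
Discarding finitely many generations does not affect (2.3). Thus $\mu_{R_i}\to\nu$ for some $R_i\in\mathcal F$ with $\ell(R_i)/\operatorname{diam}E\to0$. By regularity, $\nu$ is $d$-regular, $0\in\operatorname{supp}\nu$, and the supports converge locally in the Hausdorff sense.

Consider the linear subspace
$$W=\Big\{\int\nabla\phi\,d\nu:\ \phi\in C_c^\infty(\mathbb R^n)\Big\}\subset\mathbb R^n.$$
For $v\in W^\perp$ we have $\partial_v\nu=0$ as a distribution. So $\nu$ is invariant under translations by $W^\perp$, and its support is a union of translates of $W^\perp$. In particular, $\dim W^\perp\le d$. If equality held, then $d$ would be an integer, and $R_i$ would be $\epsilon_0$-good for large $i$, with $\Pi=x_{R_i}+\ell(R_i)\operatorname{supp}\nu$. Therefore $\dim W^\perp<d$.

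Let $\pi$ be the orthogonal projection onto $W$. Its rows lie in $W$, so there is $\Phi\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ with $\int D\Phi\,d\nu=\pi$. Fix $A\ge2$ with $\operatorname{supp}\Phi\subset B(0,A)$. By (2.3), the cubes $R\in\mathcal D$ satisfying
$$A\ell(R)\le\operatorname{diam}E,\qquad\Big|\int D\Phi\,d\mu_R-\pi\Big|<\eta$$
form a non-Carleson family. For each of them choose a cube $Q\supset E\cap B(x_R,A\ell(R))$ with $\ell(Q)\sim A\ell(R)$. Each $Q$ is chosen boundedly many times. Hence the chosen cubes in at least one system form a non-Carleson family $\mathcal G$.

For $Q\in\mathcal G$, take one corresponding $R$ and set
$$\Phi_Q(x)=\mu(Q)\,\ell(R)^{1-d}\,\Phi\big((x-x_R)/\ell(R)\big).$$
Then $(D\Phi_Q)_Q=\int D\Phi\,d\mu_R$, and (2.1) holds with $L$ depending only on $E$ and $\Phi$. ∎

The next lemma is a standard consequence of the failure of the Carleson condition; compare [NTV].

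**Lemma 2.3.** *Let $\mathcal G$ be non-Carleson, $T\in\mathbb N$ and $\delta\in(0,1)$. There are a cube $P$, a set $Z\subset P$ with $\mu(Z)\le\mu(P)/4$, and finite partitions $\mathcal L_0=\{P\},\mathcal L_1,\dots,\mathcal L_T$ of $P$ into cubes such that:*

*(i) each $Q'\in\mathcal L_{k+1}$ lies in some $Q\in\mathcal L_k$, and $\ell(Q')\le\delta\ell(Q)$;*

*(ii) for $k\ge1$, each cube of $\mathcal L_k$ that is not contained in $Z$ belongs to $\mathcal G$.*

*Proof.* Choose $s\in\mathbb N$ with $\varrho^s\le\delta$. Let $n_P(x)$ count the cubes of $\mathcal G$ that contain $x$ and are strict descendants of $P$. Suppose that $\mu\{n_P\ge sT\}\le\frac34\mu(P)$ for every $P$. Applying this repeatedly inside the $sT$-th cubes gives $\mu\{n_P\ge isT\}\le(\frac34)^i\mu(P)$, which makes $\mathcal G$ Carleson.

So there are $P$ and $k^*$ such that each point of $P$, outside a set $Z$ of measure at most $\mu(P)/4$, lies in at least $sT$ such cubes of generation at most $k^*$. Given $\mathcal L_k$, split each $Q\in\mathcal L_k$ into the maximal subcubes that are at least $s$ generations below $Q$ and either belong to $\mathcal G$ or have generation greater than $k^*$. This defines $\mathcal L_{k+1}$ and gives (i). By induction, for $x\in P\setminus Z$ and $1\le k\le T$, the cube of $\mathcal L_k$ containing $x$ is among the first $sk$ cubes counted by $n_P(x)$. This gives (ii). ∎

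A projection with kernel of dimension less than $d$ cannot collapse any cube. We need the following form of this fact.

**Lemma 2.4.** *Let $\pi$ be an orthogonal projection with $\dim\ker\pi<d$. There is $c_1\in(0,1)$ with the following property. Let $m\in\mathbb N$, $\kappa=c_1m^{-1/\alpha}$ and $\ell>0$. There is a set $\Theta_\ell$ of at most $J=J(\kappa,n)$ 1-Lipschitz functions $\mathbb R^n\to[0,\ell]$ such that*
$$\max_{\theta\in\Theta_\ell}\operatorname{dist}_R(\theta\circ\pi,V)\ge3\kappa\ell/8$$
*whenever $R\in\mathcal D$ has side $\ell$, $\dim V\le m$ and $V$ contains the constants.*

*Proof.* Let $\Theta_\ell$ be a finite $\kappa\ell/8$-net, in the uniform norm, of the compact set of 1-Lipschitz, $3\ell\mathbb Z^n$-periodic functions with values in $[0,\ell]$. By scaling, its cardinality can be taken independent of $\ell$.

Put $k=\dim\ker\pi$, so that $d-k\ge\alpha$. If $m$ balls of radius $\kappa\ell$ covered $\pi(R)$, then $Cm\kappa^{-k}$ such balls would cover $R$. This would give $1\lesssim m\kappa^{d-k}\le c_1^\alpha$, which is false for small $c_1$. Hence there are $x_0,\dots,x_m\in R$ whose projections are $\kappa\ell$-separated.

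Choose numbers $\lambda_i$ with $\sum|\lambda_i|=1$ and $\sum\lambda_iv(x_i)=0$ for all $v\in V$. Since $1\in V$, the positive $\lambda_i$ add up to $1/2$. Let
$$S=\{\pi x_i:\lambda_i>0\}+3\ell\mathbb Z^n,\qquad\theta=(\kappa\ell-\operatorname{dist}(\cdot,S))_+.$$
Then $\sum\lambda_i\theta(\pi x_i)=\kappa\ell/2$, so $\operatorname{dist}_R(\theta\circ\pi,V)\ge\kappa\ell/2$. Now replace $\theta$ by a nearest element of $\Theta_\ell$. ∎

The following theorem is the main construction.

**Theorem 2.1.** *Suppose that $E$ is not uniformly rectifiable. There are $L_1\ge1$, $c_1\in(0,1)$ and positive numbers $b_m$, $m\in\mathbb N$, with the following property. Let the spaces $V_R$, $R\in\mathcal D$, contain the constants and have dimension at most $m$. Put $\kappa=c_1m^{-1/\alpha}$. For every $N\in\mathbb N$ there are a cube $P$, functions $u_1,\dots,u_N$ on $E$ vanishing off $P$, and pairwise disjoint families $\mathcal A_1,\dots,\mathcal A_N\subset\mathcal D$ such that:*

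*(i) $\sum_j|u_j(x)-u_j(y)|\le L_1|x-y|$ for all $x,y\in E$;*

*(ii) each $\mathcal A_j$ consists of disjoint cubes contained in $P$, of side at most $\ell(P)$ and of total measure at least $b_m\mu(P)$;*

*(iii) if $a\in\mathbb R^N$, $|a_j|=\|a\|_\infty=1$ and $R\in\mathcal A_j$, then $\operatorname{dist}_R(\sum_ia_iu_i,V_R)\ge\kappa\ell(R)/4$.*

*Proof.* Take $\pi,L$ from Lemma 2.2 and $c_1,J$ from Lemma 2.4. Set
$$\epsilon=\frac\kappa{8N},\qquad\tau=\frac{c_0\epsilon}4,\qquad\delta=\frac{\epsilon\varrho\tau}{3L},$$
and fix an integer $M\ge144NL^2/\epsilon^2$. Apply Lemma 2.2 with $\eta=\epsilon/3$, and then Lemma 2.3 with $T=N(M+1)$. Put $\Phi_Q=0$ for $Q\notin\mathcal G$. Write $\mathcal P_j=\mathcal L_{j(M+1)}$ for $0\le j\le N$. For $j\ge1$, let $I_j$ be the set of the $M$ integers strictly between $(j-1)(M+1)$ and $j(M+1)$.

*Step 1: staircases close to $\pi$.* On $E$, define
$$F_k=\sum_{Q\in\mathcal L_k}\Phi_Q,\qquad H_j=\pi-\frac1M\sum_{k\in I_j}F_k.$$
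At most two terms contribute to $F_k(x)-F_k(y)$, so $H_j$ is $(1+2L)$-Lipschitz. Moreover,
$$|H_j-\pi|\le L\delta\ell(Q)\quad\text{on each }Q\in\mathcal P_{j-1}.\tag{2.4}$$
Call $Q'\in\mathcal P_j$, $j\ge1$, *flat* if $H_j|_{Q'}$ is $\epsilon$-Lipschitz. We claim that the nonflat cubes of $\mathcal P_1,\dots,\mathcal P_N$ together cover at most half of the measure of $P$.

Give $P$ the normalized measure, and let $\mathbb E_k$ be conditional expectation with respect to $\mathcal L_k$. Set $\xi_k=D\Phi_Q$ on $Q\in\mathcal L_k$, and
$$S_j=\frac1M\sum_{k\in I_j}(\mathbb E_{k+1}\xi_k-\mathbb E_k\xi_k).$$
The summands are martingale differences bounded by $2L$. Hence $\mathbb E|S_j|^2\le4L^2/M$. The function $S_j$ is constant on each cube of $\mathcal P_j$.

Suppose that $Q'\in\mathcal P_j$ is not contained in $Z$ and that $|S_j|\le\epsilon/3$ on $Q'$. Let $Q_k\in\mathcal L_k$ contain $Q'$. On $Q'$, the map $H_j$ agrees with the smooth map $\pi-M^{-1}\sum_{k\in I_j}\Phi_{Q_k}$. For $z$ in the convex hull of $Q'$, (2.1) gives
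$$|D\Phi_{Q_k}(z)-(D\Phi_{Q_k})_{Q_{k+1}}|\le L\delta\le\epsilon/3.$$
Also $Q_k\in\mathcal G$, so (2.2) applies to it. The derivative of the smooth map is therefore at most $\epsilon/3+|S_j|+\eta\le\epsilon$ on this convex hull, and $Q'$ is flat. By Chebyshev's inequality, the nonflat cubes cover a proportion at most
$$\frac14+\frac{36NL^2}{M\epsilon^2}\le\frac12.$$

*Step 2: adding the staircases.* Call $Q\in\mathcal P_j$ *alive* if the cubes of $\mathcal P_1,\dots,\mathcal P_j$ that contain it are all flat. In particular, $P$ is alive. For each alive $Q\in\mathcal P_{j-1}$ we shall choose a 1-Lipschitz function $\theta_Q\ge0$ on $\mathbb R^n$. Set
$$u_j(x)=\min\big\{\theta_Q(H_j(x)),\ \epsilon\,(c_0\ell(Q)-|x-x_Q|)_+\big\}\qquad(x\in Q),$$
and let $u_j=0$ outside these cubes. The second entry of the minimum is $\epsilon$-Lipschitz and vanishes on $E\setminus Q$.

Fix $x,y\in E$. There are four cases for each $j$.

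- If no cube of $\mathcal P_{j-1}$ contains both points, then $0\le u_j(x),u_j(y)\le\epsilon|x-y|$.
- If both lie in a cube of $\mathcal P_{j-1}$ that is not alive, then $u_j(x)=u_j(y)=0$.
- If both lie in one alive cube of $\mathcal P_j$, then $|u_j(x)-u_j(y)|\le\epsilon|x-y|$ by flatness.
- Otherwise, they share an alive cube of $\mathcal P_{j-1}$ but no alive cube of $\mathcal P_j$. This happens for at most one $j$, and then $|u_j(x)-u_j(y)|\le(1+2L)|x-y|$.

Since $N\epsilon\le1$, (i) holds with $L_1=2+2L$.

*Step 3: the choice of $\theta_Q$.* Let $Q\in\mathcal P_{j-1}$ be alive. Choose a dyadic side $\ell$ with $\varrho\tau\ell(Q)<\ell\le\tau\ell(Q)$. The cubes $R\in\mathcal D$ of side $\ell$ that meet $B(x_Q,c_0\ell(Q)/4)$ lie in $B(x_Q,c_0\ell(Q)/2)$, and their total measure is at least $c\mu(Q)$. By Lemma 2.4, a single $\theta_Q\in\Theta_\ell$ satisfies
$$\operatorname{dist}_R(\theta_Q\circ\pi,V_R)\ge3\kappa\ell/8\tag{2.5}$$
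for a subfamily of total measure at least $c\mu(Q)/J$. Let $\mathcal A_j$ be the union of these subfamilies over all alive $Q$. Step 1 gives (ii) with $b_m=c/(2J)$. For $i>j$, the cubes of $\mathcal A_i$ inside $Q$ have side at most $\delta\ell(Q)<\ell$. So no cube belongs to two of the families.

Let $R\in\mathcal A_j$ lie in $Q$. On $R$, the second entry in the definition of $u_j$ is at least $\ell$, so $u_j=\theta_Q\circ H_j$ there. By (2.4), $|u_j-\theta_Q\circ\pi|\le\epsilon\ell$ on $R$. For $i<j$, the cube $R$ lies in an alive cube of $\mathcal P_i$, so $u_i$ oscillates by at most $\epsilon\ell$ on $R$. For $i>j$, we have $0\le u_i\le\epsilon\delta\ell(Q)\le\epsilon\ell$ on $R$. Thus, up to a constant, $\sum_ia_iu_i$ differs from $a_j\theta_Q\circ\pi$ on $R$ by at most $N\epsilon\ell=\kappa\ell/8$. Now (2.5) gives (iii). ∎

*Proof of Theorem 1.1.* (i) Take an optimal $\epsilon$-approximating collection, add the constants to each space, and put $m=m_E(\epsilon)+1$. Apply Theorem 2.1, and consider the 1-Lipschitz function $u=L_1^{-1}\sum_ju_j$. If $\epsilon<\kappa/(4L_1)$, then $\operatorname{dist}_R(u,V_R)>\epsilon\ell(R)$ for every $R\in\bigcup_j\mathcal A_j$. The measures of these cubes add up to at least $Nb_m\mu(P)$, while boundedly many cubes of $\mathcal D$ of side $\ell(P)$ cover $P$. For large $N$ this contradicts the Carleson bound. Hence $\epsilon\ge c_1m^{-1/\alpha}/(4L_1)$, which proves (i).

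(ii) Uniform rectifiability implies the WALA by [DS]. The WALA implies the generalized WALA, which makes $m_E$ bounded. Part (i) closes the circle.

(iii) Let $\lambda=4^{-1/\alpha}$, and let $\Gamma_0\subset[0,1]^2$ be the four-corner Cantor set with ratio $\lambda$. Put $\Gamma=\bigcup_{i\ge0}\lambda^{-i}\Gamma_0$, $k=d-\alpha$ and $E=\Gamma\times\mathbb R^k$. Then $E$ is $d$-regular. It is not uniformly rectifiable: either $d$ is not an integer, or $\alpha=1$ and $E$ has no approximate tangent $d$-plane at any point.

Let $R$ have side $\ell$ and centre $(y_R,z_R)$. Partition $\Gamma\cap\overline B(y_R,\ell)$ into at most $C\epsilon^{-\alpha}$ sets $\Gamma_i\subset B(y_i,\epsilon\ell/4)$, with $y_i\in\Gamma_i$. Let $V_R$ consist of the functions that are, on each $\Gamma_i\times\mathbb R^k$, affine functions of $z\in\mathbb R^k$ alone. Then $\dim V_R\lesssim\epsilon^{-\alpha}$. If $k=0$, no cube is exceptional and we are done.

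Let $k\ge1$, let $u$ be 1-Lipschitz, and suppose that $\operatorname{dist}_R(u,V_R)>\epsilon\ell$. Then, for some $i$ and every $y\in\Gamma\cap B(y_i,\epsilon\ell/4)$,
$$|y-y_R|\le2\ell,\qquad\inf_{v\text{ affine}}\ \sup_{\overline B(z_R,\ell)}|u(y,\cdot)-v|>\epsilon\ell/2.\tag{2.6}$$
These points $y$ have $\mathcal H^\alpha$-measure at least $c(\epsilon\ell)^\alpha$. For fixed $y$, the balls $B(z_R,\ell)$ of one generation with $|y-y_R|\le2\ell$ have bounded overlap. The WALA holds in $\mathbb R^k$ by Dorronsoro's theorem [D]. So the sum of $\ell(R)^k$ over the subcubes $R$ of a cube $P$ that satisfy (2.6) is at most $C(\epsilon)\ell(P)^k$. Integrating over $y\in\Gamma\cap\overline B(y_P,3\ell(P))$ gives the Carleson bound. ∎

**Remark 2.1.** The converse problem for the WALA was solved for $d=1$ in [DS]; see [AMV] for a later account of the problem. We also recall an announcement by A. Merlo of a proof for affine approximation, based on Alberti representations. We have not been able to verify this, and we claim no priority for the affine case. Theorem 1.1 allows arbitrary spaces whose dimensions grow as $\epsilon\to0$, and it determines the critical growth.

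Lemma 2.1 was used by Azzam [A] to derive uniform rectifiability from a Poincaré inequality. The idea of building badly differentiable functions in directions transverse to those along which a measure decomposes is central to Alberti and Marchese [AM]. The maps $H_j$ play the role of the width functions in that theory. Here they come from one test function and the law of large numbers.

## 3 Hajłasz–Sobolev spaces on regular sets

For $\sigma>0$, set
$$u^\sharp_\sigma(x)=\sup_{r>0}r^{-1}\inf_{c\in\mathbb R}\big[(|u-c|^\sigma)_{B(x,r)}\big]^{1/\sigma}.$$
By doubling, if $x$ is a density point of $A\subset X$, then
$$\operatorname{dist}(y,A)=o(|x-y|)\quad\text{as }y\to x.\tag{3.1}$$

**Lemma 3.1.** *Let $p\in(1,\infty)$.*

*(i) For $\sigma\in\{1,p\}$, we have $\|u\|_{\dot M^{1,p}(X)}\sim\|u^\sharp_\sigma\|_p$.*

*(ii) If $u$ is Lipschitz and (1.1) holds on a measurable set $A$, then $\operatorname{Lip}u\le2g$ almost everywhere on $A$.*

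*(iii) Let $g$ be a gradient of $u$ and let $t>0$. There is a $2t$-Lipschitz function $u_t$ equal to $u$ almost everywhere on $\{g\le t\}$, and $4g\mathbf 1_{\{g>t\}}$ is a gradient of $u-u_t$. If $|u|\le g$, we can also arrange that $|u_t|\le t$.*

*Proof.* Part (i) is contained in [GKZ, Corollary 3.1(i)]. For (ii), apply (3.1) to the sets $A\cap\{g\le t\}$, $t\in\mathbb Q$. Part (iii) is the truncation of [H]: take a McShane extension from $\{g\le t\}$, cut it off at $\pm t$ if $|u|\le g$, and use the triangle inequality. ∎

By (iii), Lipschitz functions are dense in $\dot M^{1,p}(X)$.

*Proof of Theorem 1.2.* The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) are standard.

*(iv)$\Rightarrow$(i).* Suppose that (i) fails. Apply Theorem 2.1 with each $V_R$ equal to the constants. Let $u=\sum a_iu_i$, where $|a_j|=\|a\|_\infty=1$. The function $L_1\mathbf 1_P$ is a gradient of $u$.

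Each $R\in\mathcal A_j$ contains points $x,y$ with $|u(x)-u(y)|\ge\kappa\ell(R)/4$. Half of this difference persists on the balls of radius $\kappa\ell(R)/(16L_1)$ about $x$ and $y$. Hence $u^\sharp_1\gtrsim1$ on $R$. By Lemma 3.1(i),
$$\Big\|\sum_{i=1}^Na_iu_i\Big\|_{\dot M^{1,p}(E)}\sim\mu(P)^{1/p}\|a\|_\infty,$$
with constants independent of $N$. So (iv) fails.

*(i)$\Rightarrow$(ii).* It suffices to define the embedding on Lipschitz functions $u\in\dot M^{1,p}(E)$. Let $g\in L^p$ be a gradient of $u$. Fix a dyadic system and a generation $k$.

*Step 1: a linear map.* In every cube $P$, choose a compact set $F_P$ with $\mu(F_P)\gtrsim\mu(P)$ and a uniformly bi-Lipschitz map $\psi_P:F_P\to\mathbb R^d$. Let $\operatorname{ch}(P)$ consist of the maximal subcubes of $P$ that miss $F_P$. They partition $P\setminus F_P$. Let $\mathcal T(P)$ consist of the subcubes of $P$ that meet $F_P$.

Starting from generation $k$ and iterating $\operatorname{ch}$, we obtain a family $\mathcal S$. The sets $F_P$, $P\in\mathcal S$, are disjoint, so $\mathcal S$ is Carleson. The families $\mathcal T(P)$, $P\in\mathcal S$, partition the cubes of generation at least $k$.

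Fix $P\in\mathcal S$, and write $\psi=\psi_P$ and $Y=\psi(F_P)$. Let $\{I\}$ be the Whitney cubes of $\mathbb R^d\setminus Y$, with the usual partition of unity $\{\phi_I\}$. Choose $x_I\in F_P$ with $\psi(x_I)$ nearest to $I$. Choose $Q_I\in\mathcal T(P)$ containing $x_I$, with $\ell(Q_I)\sim\min\{\ell(I),\ell(P)\}$, and with $Q_I=P$ if $\ell(I)\ge\ell(P)$. Define
$$f_P=u\circ\psi^{-1}\ \text{ on }Y,\qquad f_P=\sum_Iu_{Q_I}\phi_I\ \text{ off }Y.$$
This Whitney extension is Lipschitz, since $|u_{Q_I}-u(x_I)|\le C(u)\ell(I)$.

For $R\in\operatorname{ch}(P)$, choose $y_R\in F_P$ in the dyadic parent of $R$, and put $B_R=B(\psi(y_R),\ell(R))\subset\mathbb R^d$. Set
$$w_P=\sum_{R\in\operatorname{ch}(P)}\frac{u-(f_P)_{B_R}}{\ell(R)}\mathbf 1_R.$$
The map $u\mapsto(\nabla f_P,w_P)_{P\in\mathcal S}$ is linear and annihilates constants.

The cubes $R\in\operatorname{ch}(P)$ for which $B_R$ lies in a given ball of radius $r$ are disjoint and lie in a set of diameter at most $Cr$. Their total measure is thus at most $Cr^d$. Carleson's embedding theorem in $\mathbb R^d$ gives
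$$\sum_{R\in\operatorname{ch}(P)}\mu(R)\,(|v|_{B_R})^p\lesssim\|v\|^p_{L^p(\mathbb R^d)}.\tag{3.2}$$

*Step 2: the upper bound.* For a large fixed $C_1$, put
$$h_P=(g\circ\psi^{-1})\mathbf 1_Y+\sum_{\ell(I)\le C_1\ell(P)}g_{Q_I}\mathbf 1_{\operatorname{supp}\phi_I}.$$
Averaging (1.1) gives
$$|u_Q-u_{Q'}|\le\operatorname{diam}(Q\cup Q')\,(g_Q+g_{Q'}).\tag{3.3}$$
Hence $|\nabla f_P|\lesssim h_P$ off $Y$. The same holds almost everywhere on $Y$, by Lemma 3.1(ii).

For $Q\in\mathcal T(P)$, the cubes $I$ with $\ell(I)\le C_1\ell(P)$ and $Q_I\subset Q$ lie in a ball of radius $C\ell(Q)$. Their total volume is therefore at most $C\mu(Q)$. Every subcube of $Q$ belongs either to $\mathcal T(P)$ or to some $\mathcal T(P')$ with $P'\in\mathcal S$, $P'\subset Q$. Since $\mathcal S$ is Carleson, the weights $|I|$ placed on the cubes $Q_I$, for all $P\in\mathcal S$ and all $\ell(I)\le C_1\ell(P)$, satisfy the Carleson condition. The dyadic Carleson embedding theorem and the disjointness of the $F_P$ now give
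$$\sum_{P\in\mathcal S}\|h_P\|_p^p\lesssim\|g\|_p^p.\tag{3.4}$$

For $R\in\operatorname{ch}(P)$ and almost every $z\in B_R$, (1.1) and (3.3) give $|f_P(z)-u_R|\lesssim\ell(R)[h_P(z)+g_R]$. Also,
$$\ell(R)^{-p}\int_R|u-u_R|^p\,d\mu\lesssim\mu(R)\inf_R(u^\sharp_p)^p\lesssim\int_{F_R}(u^\sharp_p)^p\,d\mu.$$
Consequently,
$$\int_R|w_P|^p\,d\mu\lesssim\int_{F_R}(u^\sharp_p)^p\,d\mu+\mu(R)(g_R)^p+\mu(R)\big((h_P)_{B_R}\big)^p.$$
Sum over $R$ and $P$. For the first term use Lemma 3.1(i) with $\sigma=p$, for the second the Carleson property of $\mathcal S$, and for the third (3.2) and (3.4). We obtain
$$\sum_{P\in\mathcal S}\big(\|\nabla f_P\|_p^p+\|w_P\|_p^p\big)\lesssim\|u\|^p_{\dot M^{1,p}(E)}.\tag{3.5}$$

*Step 3: the lower bound.* Let $v=\mathcal M|\nabla f_P|$. In $\mathbb R^d$ we have the classical inequality
$$|f_P(z)-f_P(z')|\lesssim|z-z'|\,[v(z)+v(z')].\tag{3.6}$$
Define $\beta_P$ to be $v\circ\psi$ on $F_P$, $|w_P|+v_{B_R}$ on each $R\in\operatorname{ch}(P)$, and $0$ off $P$. By (3.2), $\|\beta_P\|_p\lesssim\|\nabla f_P\|_p+\|w_P\|_p$.

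Let $Q\in\mathcal T(P)$. Every $R\in\operatorname{ch}(P)$ that meets $Q$ is contained in $Q$. The corresponding balls $B_R$, together with $\psi(F_P\cap Q)$, lie in a set of diameter at most $C\ell(Q)$. We have $u=f_P\circ\psi$ on $F_P$ and $u=(f_P)_{B_R}+\ell(R)w_P$ on $R$. Averaging (3.6) therefore gives
$$|u(x)-u(y)|\lesssim\ell(Q)[\beta_P(x)+\beta_P(y)]\qquad(x,y\in Q).$$
Thus $\ell(Q)^{-1}(|u-u_Q|)_Q\lesssim\mathcal M\beta_P$ on $Q$. Taking the supremum over all cubes of generation at least $k$, we find
$$\Big\|\sup_Q\ell(Q)^{-1}(|u-u_Q|)_Q\mathbf 1_Q\Big\|_p^p\lesssim\sum_{P\in\mathcal S}\|\mathcal M\beta_P\|_p^p\lesssim\sum_{P\in\mathcal S}\big(\|\nabla f_P\|_p^p+\|w_P\|_p^p\big).\tag{3.7}$$

Let $\mathcal J_k$ be the direct sum of our linear maps over the adjacent systems. It takes values in an $L^p$ space. If $E$ is bounded, let $k$ be the first generation. Then adjacency, (3.5), (3.7) and Lemma 3.1(i) give $\|\mathcal J_ku\|_p\sim\|u\|_{\dot M^{1,p}(E)}$.

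If $E$ is unbounded, the upper bound is uniform in $k$, and the lower bound holds for $\liminf_{k\to-\infty}\|\mathcal J_ku\|_p$ by monotone convergence. So $u\mapsto(\mathcal J_ku)_{k\le0}$ is an embedding into an ultraproduct of $L^p$ spaces. Such an ultraproduct is an $L^p$ space [He]. ∎

**Remark 3.1.** The closest earlier result to (i)$\Rightarrow$(ii) that we know is the Dorronsoro-type square function estimate on uniformly rectifiable sets of Azzam, Mourgoglou and Villa [AMV]. Our proof does not use square functions. It depends on the freedom, provided by [GKZ], to take the inner exponent $\sigma$ as large as $p$.

## 4 Reflexivity and nonreflexivity

For a Lipschitz function $f$ on $X$, put
$$\Lambda f(x)=\sup_{y\ne x}\frac{|f(x)-f(y)|}{|x-y|}.$$
We say that $X$ *has staircases* if there are a compact set $K$, a number $c>0$ and 1-Lipschitz functions $f_j$ on $X$ such that
$$\sup|f_j|\to0,\qquad\operatorname{lip}f_j\to0\text{ in measure on }K,\qquad\mu(K\cap\{\Lambda f_j>c\})\ge c.\tag{4.1}$$

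**Lemma 4.1.** *If $X$ is not a Lipschitz differentiability space, then it has staircases.*

*Proof.* Call a Borel set $U$ *tame* if there is $C_U$ such that $\operatorname{Lip}f\le C_U\operatorname{lip}f$ almost everywhere on $U$ for every Lipschitz $f$. Keith's theorem [K], in the form given in [B, Section 10], says that $X$ is a Lipschitz differentiability space if countably many tame sets cover it. By exhaustion, there is therefore a compact set $K$ of positive measure with no tame subset of positive measure.

Fix $\epsilon>0$. Every Borel subset of $K$ of positive measure contains a compact set $A$ of positive measure on which some Lipschitz function $h$ satisfies
$$\tfrac14<\operatorname{Lip}h<\tfrac12,\qquad\operatorname{lip}h<\epsilon.$$
Indeed, take a function violating tameness with a large constant, and multiply it by a suitable number. By Egorov's theorem, after shrinking $A$ we may also assume that $h|_A$ is 1-Lipschitz.

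By exhaustion, finitely many disjoint such sets $A_i$, with functions $h_i$, cover $K$ up to measure $\epsilon$. Let $t>0$ be smaller than $\epsilon$ and than their mutual distances. The function equal to $\operatorname{dist}(h_i,t\mathbb Z)$ on $A_i$ is 1-Lipschitz on $\bigcup A_i$. Extend it to a 1-Lipschitz function $f:X\to[0,t]$. By (3.1), $\operatorname{Lip}f=\operatorname{Lip}h_i$ and $\operatorname{lip}f=\operatorname{lip}h_i$ almost everywhere on $A_i$. Since $\Lambda f\ge\operatorname{Lip}f$, letting $\epsilon\to0$ gives (4.1). ∎

The next lemma makes such functions locally constant on a large set.

**Lemma 4.2.** *For each $\epsilon>0$ there is $\eta>0$ with the following property. Let $f$ be 1-Lipschitz on $X$, with $\operatorname{lip}f<\eta$ on a compact set $K$ of positive measure, and let $t>0$. Then there are a compact set $K'\subset K$ with $\mu(K\setminus K')\le\epsilon\mu(K)$ and a finite-valued 2-Lipschitz function $v$ on $K'$ with $|v-f|\le t$.*

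*Proof.* Let $J$ be a large integer and let $\eta=1/(8J)$. Each $x\in K$ has arbitrarily small radii $r\le t$ such that $|f-f(x)|\le\eta r$ on $B(x,r)$. By doubling and the pigeonhole principle, there is $s\in[r/2,3r/4]$ with
$$\mu\big(\overline B(x,s)\setminus\overline B(x,s-r/(4J))\big)\le CJ^{-1}\mu(\overline B(x,s)).$$
By Vitali's covering theorem, finitely many disjoint such balls $\overline B(x_i,s_i)$, of total measure at most $2\mu(K)$, cover $K$ up to measure $\epsilon\mu(K)/2$. Let $K'$ be the part of $K$ in the smaller balls $\overline B(x_i,s_i-r_i/(4J))$, and put $v=f(x_i)$ on the $i$-th piece. The measure estimate holds if $J\ge4C/\epsilon$.

If $x$ and $y$ lie in different pieces $i$ and $j$, then $|x-y|\ge\max\{r_i,r_j\}/(4J)$. Hence
$$|v(x)-v(y)|\le|x-y|+\eta(r_i+r_j)\le2|x-y|.\qquad∎$$

**Lemma 4.3.** *Suppose that (4.1) holds. There is a linear map $T$ from $\ell^\infty$ to the Lipschitz functions supported in a fixed ball such that the supremum and the Lipschitz constant of $|Ta|$ and $Ta$, respectively, are at most $C\|a\|_\infty$, and*
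$$\mu\big(K\cap\{\operatorname{Lip}(Ta)\ge c|a_m|\}\big)\ge c/4\qquad(a\in\ell^\infty,\ m\in\mathbb N).\tag{4.2}$$

*Proof.* We select a subsequence inductively, still denoting it by $f_j$. Put $s_0=1$. At step $j$, go so far along the sequence that $\sup|f_j|\le2^{-j}s_{j-1}$ and that Lemma 4.2 can be applied on a compact subset of $K$ with total loss of measure at most $2^{-j}c/4$. Choose $r_j>0$ such that
$$A_j=\{x\in K:\ |f_j(x)-f_j(y)|>c|x-y|\text{ for some }y\text{ with }|x-y|>r_j\}$$
has measure at least $c/2$. Lemma 4.2 gives a compact set $K_j\subset K$ and a finite-valued 2-Lipschitz function $v_j$ on $K_j$ with
$$\mu(K\setminus K_j)\le2^{-j}c/4,\qquad|v_j-f_j|\le2^{-j}\min\{r_j,s_{j-1}\}.$$
Choose $0<s_j\le\min\{r_j,s_{j-1}/2\}$ such that $v_j(x)=v_j(y)$ whenever $|x-y|<s_j$.

Let $K_\infty=\bigcap K_j$. Since $|v_i|\le2^{1-i}s_{i-1}$,
$$\sum_{i>j}|v_i(x)-v_i(y)|\le2^{2-j}s_j\qquad(x,y\in K_\infty).\tag{4.3}$$
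For $x\ne y$, take the least $j\ge1$ with $s_j\le|x-y|$. The differences with $i<j$ vanish, so $\sum_i|v_i(x)-v_i(y)|\le4|x-y|$. Thus $(v_i)_i:K_\infty\to\ell^1$ is Lipschitz.

Banach-valued Lipschitz maps on a doubling subset of a metric space extend to the whole space [LN]. Extend $(v_i)_i$ in this way, and multiply it by a compactly supported Lipschitz function equal to 1 on $K$. Let $\gamma:\mathbb N\to\mathbb N$ take every value infinitely often, and define
$$Ta=\sum_ia_{\gamma(i)}v_i.$$

It remains to prove (4.2). Fix $m$. The points of $K_\infty$ that lie in $A_j$ for infinitely many $j\in\gamma^{-1}(m)$ have measure at least $c/4$. Let $x$ be such a point that is also a density point of $K_\infty$. Along these $j$, let $y_j$ be as in the definition of $A_j$. Then
$$r_j<|x-y_j|\le2^{1-j}s_{j-1}/c.$$
By (3.1), there are $y_j'\in K_\infty$ with $|y_j-y_j'|=o(|x-y_j|)$. It follows that
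$$|v_j(x)-v_j(y_j')|\ge(c-o(1))|x-y_j'|.$$
For large $j$ we have $|x-y_j'|<s_{j-1}$, so the differences with $i<j$ vanish. Those with $i>j$ add up to $o(|x-y_j'|)$, by (4.3). Hence $\operatorname{Lip}(Ta)(x)\ge c|a_m|$. ∎

*Proof of Theorem 1.3.* If $X$ is not a Lipschitz differentiability space, then Lemmas 4.1, 4.3 and 3.1(ii) give $\|Ta\|_{M^{1,p}(X)}\sim\|a\|_\infty$. This is the required copy of $\ell^\infty$.

Now let $X$ be a Lipschitz differentiability space. By uniqueness of differentials, $\xi\mapsto\operatorname{Lip}(\xi\cdot\varphi_i)(x)$ is a norm for almost every $x\in U_i$. After subdividing the charts, we may assume that $\mu(U_i)<\infty$ and that $\operatorname{Lip}u\sim|Du|$ on $U_i$, with constants depending on $i$. Let $\mathcal H$ be a weighted Hilbert sum of the spaces $L^2(U_i;\mathbb R^{n_i})$, with positive weights so small that $\|Du\|_{\mathcal H}\le1$ for all 1-Lipschitz $u$. Then $\mathcal H$ is separable, and $Du_j\to0$ in $\mathcal H$ implies that $\operatorname{Lip}u_j\to0$ in measure on compact sets.

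*Step 1: $X$ has no staircases.* Otherwise, let $T$ be as in Lemma 4.3. There are uncountably many sets $S\subset\mathbb N$, and $\mathcal H$ is separable. So there are $S_j\ne S_j'$ with $D(T(\mathbf 1_{S_j}-\mathbf 1_{S_j'}))\to0$. This contradicts (4.2).

Fix $x_0\in X$. Let $\mathcal K_R$ be the convex set of $R$-Lipschitz functions that are bounded by $R$ and vanish off $\overline B(x_0,R)$. We claim that
$$u_j\in\mathcal K_R,\quad\sup|u_j|+\|Du_j\|_{\mathcal H}\to0\quad\Longrightarrow\quad\|u_j\|_{M^{1,p}(X)}\to0.\tag{4.4}$$
Indeed, $\mathbf 1_{\overline B(x_0,R)}\Lambda u_j$ is a gradient of $u_j$ and is bounded by $R$. It tends to zero in measure, since otherwise a subsequence of $u_j/R$ would satisfy (4.1) on the compact set $\overline B(x_0,R)$.

Applying (4.4) to differences, which lie in $\mathcal K_{2R}$, and using the separability of $C(\overline B(x_0,R))\times\mathcal H$, we see that $\mathcal K_R$ is separable in $M^{1,p}(X)$.

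*Step 2: separability.* For $0\le G\in L^p$, let $\mathcal B_G$ be the set of all $u$ with $|u|\le G$ that have $G$ as a gradient. We claim that
$$\sup_{u\in\mathcal B_G}\ \inf_{w\in\mathcal K_R}\|u-w\|_{M^{1,p}(X)}\to0\quad\text{as }R\to\infty.\tag{4.5}$$
Take $u_t$ from Lemma 3.1(iii). Then $|u_t|\le\min\{t,G\}$ almost everywhere, $5G$ is a gradient of $u_t$, and
$$\|u-u_t\|_{M^{1,p}(X)}\le6\|G\mathbf 1_{\{G>t\}}\|_p.$$
Let $\zeta:X\to[0,1]$ be 1-Lipschitz, equal to 1 on $B(x_0,t)$ and to 0 off $B(x_0,t+1)$. If $\zeta(x)\le\zeta(y)$, then
$$|(1-\zeta)u_t(x)-(1-\zeta)u_t(y)|\le(1-\zeta(y))|u_t(x)-u_t(y)|+(\zeta(y)-\zeta(x))|u_t(x)|.$$
So $6G\mathbf 1_{X\setminus B(x_0,t)}$ is both a gradient and a majorant of $(1-\zeta)u_t$. Since $\zeta u_t\in\mathcal K_{3t}$ for $t\ge1$, (4.5) follows. In particular, $\bigcup_{R\in\mathbb N}\mathcal K_R$ is dense, and $M^{1,p}(X)$ is separable.

*Step 3: reflexivity.* By *tail combinations* of a sequence $(u_j)$ we mean a sequence whose $j$-th term lies in the convex hull of $\{u_k:k\ge j\}$. We show that every bounded sequence in $M^{1,p}(X)$ has norm-convergent tail combinations. Then every bounded linear functional attains its norm, and James's theorem gives reflexivity.

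Choose gradients $g_j$ of $u_j$ that are bounded in $L^p$. Since $p>1$, Mazur's lemma gives tail combinations of $|u_j|+g_j$ that converge in $L^p$. A subsequence of them is dominated by some $G\in L^p$. Taking the same combinations of the $u_j$, we may assume that all $u_j$ lie in $\mathcal B_G$.

By (4.5), for each $m$ there are $R_m$ and $w_{j,m}\in\mathcal K_{R_m}$ with $\|u_j-w_{j,m}\|_{M^{1,p}(X)}\le1/m$ for all $j$. By the Arzelà–Ascoli theorem and a diagonal argument, we may assume that $(w_{j,m})_j$ converges uniformly for each $m$. The vectors $(2^{-m}R_m^{-1}Dw_{j,m})_m$ form a bounded sequence in the Hilbert space $\ell^2(\mathcal H)$, so they have norm-convergent tail combinations. By (4.4), the same combinations of $(w_{j,m})_j$ are Cauchy in $M^{1,p}(X)$ for each $m$. They stay within $1/m$ of the corresponding combinations of $(u_j)$. The latter are therefore Cauchy, and the proof is complete. ∎

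**Remark 4.1.** Under a $p$-Poincaré inequality, the reflexivity of $M^{1,p}(X)$ follows from the work of Cheeger [C] and of Keith and Zhong [KZ]. Rissanen [R] showed that reflexivity and separability fail on certain self-similar Cantor sets. Theorem 1.3 locates the boundary between these behaviours and shows that it does not depend on $p$. By contrast, the Sobolev space defined by upper gradients is reflexive on every complete doubling space [ACD].

Summing functions that are flat at fine scales in order to contradict differentiability is a method of Bate [B] and Schioppa [S]. Lemma 4.3 is a linear version of it.

## References

[A] J. Azzam, Poincaré inequalities and uniform rectifiability, Rev. Mat. Iberoam. 37 (2021), 2161–2190.

[ACD] L. Ambrosio, M. Colombo and S. Di Marino, Sobolev spaces in metric measure spaces: reflexivity and lower semicontinuity of slope, Adv. Stud. Pure Math. 67 (2015), 1–58.

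[AM] G. Alberti and A. Marchese, On the differentiability of Lipschitz functions with respect to measures in the Euclidean space, Geom. Funct. Anal. 26 (2016), 1–66.

[AMV] J. Azzam, M. Mourgoglou and M. Villa, Quantitative differentiability on uniformly rectifiable sets, preprint, 2023.

[B] D. Bate, Structure of measures in Lipschitz differentiability spaces, J. Amer. Math. Soc. 28 (2015), 421–482.

[C] J. Cheeger, Differentiability of Lipschitz functions on metric measure spaces, Geom. Funct. Anal. 9 (1999), 428–517.

[D] J. R. Dorronsoro, A characterization of potential spaces, Proc. Amer. Math. Soc. 95 (1985), 21–31.

[DS] G. David and S. Semmes, Analysis of and on Uniformly Rectifiable Sets, Math. Surveys Monogr. 38, Amer. Math. Soc., 1993.

[GKZ] A. Gogatishvili, P. Koskela and Y. Zhou, Characterizations of Besov and Triebel–Lizorkin spaces on metric measure spaces, Forum Math. 25 (2013), 787–819.

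[H] P. Hajłasz, Sobolev spaces on an arbitrary metric space, Potential Anal. 5 (1996), 403–415.

[He] S. Heinrich, Ultraproducts in Banach space theory, J. Reine Angew. Math. 313 (1980), 72–104.

[HK] T. Hytönen and A. Kairema, Systems of dyadic cubes in a doubling metric space, Colloq. Math. 126 (2012), 1–33.

[K] S. Keith, A differentiable structure for metric measure spaces, Adv. Math. 183 (2004), 271–315.

[KYZ] P. Koskela, D. Yang and Y. Zhou, Pointwise characterizations of Besov and Triebel–Lizorkin spaces and quasiconformal mappings, Adv. Math. 226 (2011), 3579–3621.

[KZ] S. Keith and X. Zhong, The Poincaré inequality is an open ended condition, Ann. of Math. 167 (2008), 575–599.

[LN] J. R. Lee and A. Naor, Extending Lipschitz functions via random metric partitions, Invent. Math. 160 (2005), 59–95.

[NTV] F. Nazarov, X. Tolsa and A. Volberg, On the uniform rectifiability of AD-regular measures with bounded Riesz transform operator: the case of codimension 1, Acta Math. 213 (2014), 237–321.

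[R] J. Rissanen, Wavelets on self-similar sets and the structure of the spaces $M^{1,p}(E,\mu)$, Ann. Acad. Sci. Fenn. Math. Diss. 125 (2002).

[S] A. Schioppa, Derivations and Alberti representations, Adv. Math. 293 (2016), 436–528.
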